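# Finite time blow-up for the two-dimensional FENE dumbbell model with Hölder continuous data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that strong solutions of the viscous FENE dumbbell model in the plane can become singular in finite time. There is no external force. The initial velocity has finite energy and belongs to $C^{1,\alpha}$, and the initial polymer distribution belongs to $C^\alpha$, for small $\alpha>0$. The singularity occurs for every spring constant $k>1$, as soon as the polymer density is allowed to exceed sixteen times the viscosity. Near the singular point, the velocity gradient and the stress are comparable to $(T_*-t+|x|^\alpha)^{-1}$. The proof rests on a short wave instability of fully extended dumbbells.

## 1 Introduction

We study the finite extensible nonlinear elastic (FENE) dumbbell model [2] in $\mathbb R^2$:

$$
\begin{cases}
u_t+u\cdot\nabla u-\nu\Delta u+\nabla P=\operatorname{div}\tau,\qquad \operatorname{div}u=0,\\
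\psi_t+u\cdot\nabla\psi=\operatorname{div}_R\big[-\nabla u\,R\,\psi+\psi_\infty\nabla_R\frac{\psi}{\psi_\infty}\big],\\
\tau=\int_B R\otimes\nabla\mathcal U\,\psi\,dR .
\end{cases}\tag{1.1}
$$

The elongation $R$ lies in the unit disc $B$, and there is no flux through $\partial B$. The potential is $\mathcal U=-k\log(1-|R|^2)$, and $\psi_\infty$ is the probability density proportional to $e^{-\mathcal U}$. The polymer density $\rho=\int_B\psi\,dR$ is transported by the flow. The other physical constants have been removed by rescaling $t$, $x$ and $\psi$.

Local solutions of dumbbell models were constructed by Renardy [20], by Jourdain, Lelièvre and Le Bris [13], and by Zhang and Zhang [23]. Masmoudi [17] treated all $k>0$ and obtained global solutions near equilibrium. Luo and Yin [15] worked in Besov spaces. Luo, Luo and Yin [16] proved local well-posedness with $\psi$ one derivative less regular than $u$, uniformly as the viscosity and the coupling vanish together. For the inviscid model with centre-of-mass diffusion, see [22].

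Large data are much less understood. Global weak solutions exist by a theorem of Masmoudi [18]. In two dimensions, strong solutions are global if the drag $\nabla u$ is replaced by its antisymmetric part [14, 17], and also for rod models with bounded stress [5]. Whether regularity persists for the planar system (1.1) itself is among the open problems raised in [18]. Continuation criteria for the related FENE-P model can be found in [19]. We know of no published example of a singularity for (1.1) in the plane.

We show that regularity does not persist in the Hölder class. The planar Navier–Stokes equations are globally regular, so the singularity is caused by the polymers.

In a fast extensional flow, the dumbbells are almost fully extended along a material direction $n$, and

$$\tau\simeq\rho\,(n\cdot\nabla u\,n)\,n\otimes n .$$

This is the stress of one of Ericksen's transversely isotropic fluids [9]. The viscous character of the stress of extended polymers is well known [11]. Such a stress cannot grow by stretching alone. It can, however, amplify the velocity gradient from each length scale to the next, much as a rough conductivity does [1], provided $n$ oscillates suitably on all scales. Hölder data contain only a summable amount of oscillation, so the flow has to produce the rest.

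We find that, for $\rho>16\nu$, there is a combination of extension and shear in which every plane wave perturbation of the deformation gradient grows exponentially. We superpose these waves so that they amplify the flow without changing its shape. The oscillations are prescribed at the singular time, and the instability makes them decay backward in time. The Fokker–Planck and Navier–Stokes equations can only be solved forward, and we reconcile the two directions by a degree argument.

Several ingredients come from elsewhere. Profiles that vary slowly in $\log|x|$, with the Hölder exponent as the small parameter, were used by Elgindi [8] for the Euler equations. Amplification through infinitely many scales appears in the work of Córdoba, Martínez-Zoroa and Zheng [6]. Plane waves on linear flows go back to Kelvin; see [7]. We obtain Hölder estimates by Simon's scaling method [21], and we prove uniqueness in Lagrangian variables, in the spirit of [3, 4].

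Section 2 states the result, and Section 3 collects some tools. Section 4 treats the linear problem and constructs the blow-up profile. Section 5 describes the FENE stress in a strong flow. Section 6 proves uniform estimates for approximate solutions, and Section 7 completes the proof.

## 2 Notations and main results

As in [15, 16], we set $\|\psi\|_{\mathcal L^p}^p=\int_B|\psi/\psi_\infty|^p\psi_\infty\,dR$. A *strong solution* on $[0,T]$ is a solution with

$$u\in C([0,T];L^2)\cap L^2(0,T;H^1)\cap L^\infty(0,T;C^{1,\alpha}),\qquad \psi\in L^\infty(0,T;C^\alpha(\mathbb R^2;\mathcal L^2)),$$

where $\psi$ has compact support in $x$. The equation for $\psi$ is understood along particle paths. We write $X\approx Y$ if $X/Y$ is bounded above and below by positive constants.

**Theorem 2.1.** *Let $k>1$, $\nu>0$ and $\bar\rho>16\nu$. For every sufficiently small $\alpha>0$ there are $T_*,r_*>0$ and initial data*

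$$u_0\in L^2\cap C^{1,\alpha},\quad \operatorname{div}u_0=0,\qquad 0\le\psi_0\in\bigcap_{2\le p<\infty}C_c^\alpha(\mathbb R^2;\mathcal L^p),\quad \int_B\psi_0\,dR\le\bar\rho,$$

*with the following properties.*

*(1) For each $T<T_*$, the system (1.1) has a unique strong solution on $[0,T]$.*

*(2) For $0\le t<T_*$ and $|x|\le r_*$, we have $\rho=\bar\rho$ and*

$$|\nabla u(t,x)|\approx|\tau(t,x)|\approx\frac1{T_*-t+|x|^\alpha}.$$

*For $|x|\ge r_*$, both $\nabla u$ and $\tau$ remain bounded.*

**Remark 2.2.** With densities at most one, blow-up occurs for every $\nu<1/16$. The norms $\|\nabla u\|_{L^\infty}$ and $\|\tau\|_{L^\infty}$ are not integrable on $(0,T_*)$.

**Remark 2.3.** For large $p$, the data belong to $B^s_{p,r}\times B^{s-1}_{p,r}(\mathcal L^p)$ with some $s>1+2/p$, strictly above the Lipschitz threshold. We do not reach the further condition $s>3/2$ of [16]. The cases of $C^\infty$ data and of globally constant density remain open.

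We write $A=\nabla u=(\partial_ju_i)$, $D_t=\partial_t+u\cdot\nabla$, $\xi^\perp=(-\xi_2,\xi_1)$, $D_r=\{|x|<r\}$ and $\Delta_hf(t)=f(t)-f(t-h)$. Let $\mathcal S\tau$ be the divergence free solution of $-\Delta v+\nabla P=\operatorname{div}\tau$. The operator $\mathcal R=\nabla\mathcal S$ has the symbol

$$\tau\mapsto-(L:\tau)L,\qquad L(\xi)=\xi^\perp\otimes\xi/|\xi|^2 .$$

Put $\kappa=\bar\rho/\nu$. We shall fix $\gamma\in(0,1/20)$, small in terms of $\kappa$, and set $\gamma'=\gamma/4$ and $p_0=100/\gamma$. Define

$$d(x,x')=\frac{|x-x'|}{\min(|x|,|x'|)},\qquad |f|_r=\Big(\frac1{|D_r|}\int_{D_r}|f|^{p_0}\Big)^{1/p_0}.$$

Besides $\dot C^\gamma$, we use two spaces of functions modulo constants, with norms

$$\|f\|_{\mathcal H}=\sup_{d(x,x')\le1}\frac{|f(x)-f(x')|}{d(x,x')^\gamma},\qquad \|f\|_{\mathcal X}=\inf_c\sup_{r\ge1}r^{-1/2}|f-c|_r .$$

Functions in $\mathcal H$ may grow logarithmically at $0$ and at infinity. Both $\dot C^\gamma$ and $\mathcal H$ embed in $\mathcal X$. Multipliers satisfying the Mikhlin conditions of all orders are bounded on these three spaces. This follows from the classical $C^\gamma$ and $L^p$ bounds, together with the bound $C|x|^{-3}$ on the gradient of the kernel.

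## 3 Preliminaries

**Lemma 3.1** ([12, 15, 17]). *Let $k>1$, $2\le p<\infty$, and let $A(t)$ be a bounded matrix function. The $x$-independent Fokker–Planck equation with drag $A$ is uniquely solvable in $C([0,T];\mathcal L^p)$, and $|\tau|\le C\|\psi\|_{\mathcal L^2}$. On bounded sets of data and coefficients, two solutions satisfy*

$$\|(\psi-\psi')(t)\|^2_{\mathcal L^p}\le C\|(\psi-\psi')(0)\|^2_{\mathcal L^p}+C\int_0^t|A-A'|^2 .$$

*If $\psi(0)$ is a probability density, then $\psi$ is the law of the diffusion $dR=(AR-\nabla\mathcal U)dt+\sqrt2\,d\mathsf B$, which never reaches $\partial B$.*

**Lemma 3.2.** *Strong solutions are unique.*

*Proof.* Let $X_1,X_2$ be the flows of two solutions with the same data. Put $v_i=\partial_tX_i$ and $F_i=\nabla X_i$, and denote differences in Lagrangian variables by $\delta$. Each solution satisfies

$$\partial_tv=\operatorname{div}[(\nabla v\,F^{-1}+\tau-PI)\operatorname{cof}F].$$

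By Lemma 3.1, $|\delta\tau|^2+|\delta F|^2\le C\int_0^t|\nabla\delta v|^2$.

The pressure is a singular integral of $u\otimes u-\tau\in C^\alpha\cap L^2$, so it is bounded. In Lagrangian variables, the two kernels differ by at most $C|\delta X(x)-\delta X(y)|\,|x-y|^{-3}$. Near the diagonal, cancellation gains a factor $|x-y|^\alpha$. Minkowski's inequality then gives

$$\|\delta P\|_{L^2}\le C(\|\delta\tau\|_{L^2}+\|\delta v\|_{L^2}+\|\delta X\|_{H^1}).$$

Incompressibility gives $\operatorname{cof}F_1:\nabla\delta v=-\operatorname{cof}\delta F:\nabla v_2$. Testing the difference of the equations with $\delta v$, we obtain

$$\frac d{dt}\|\delta v\|_{L^2}^2+c\|\nabla\delta v\|_{L^2}^2\le C\|\delta v\|_{L^2}^2+C\int_0^t\|\delta v\|_{H^1}^2 .$$

Gronwall's inequality shows that $\delta v=0$. ∎

For any $\varepsilon,\ell>0$, measure time, length and $\psi$ in the units $\varepsilon$, $\ell\sqrt{\varepsilon\nu}$ and $\nu$. Then $\bar\rho$ becomes $\kappa$, and (1.1) becomes

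$$
\begin{cases}
\ell^2D_tu-\Delta u+\nabla P=\operatorname{div}\tau,\qquad \tau=\varepsilon\int_BR\otimes\nabla\mathcal U\,\psi\,dR,\\
D_t\psi=\operatorname{div}_R[-AR\psi+\varepsilon\psi_\infty\nabla_R(\psi/\psi_\infty)].
\end{cases}\tag{3.1}
$$

We work with (3.1) from now on.

The distance of a stretched dumbbell from $\partial B$ will be modelled by $d\zeta=(k/\zeta-1)dt+\sqrt2\,d\mathsf b$. This process is reversible for the law proportional to $\zeta^ke^{-\zeta}d\zeta$. That law is log-concave, so there is a spectral gap. Since $k>1$, the centred function $\phi=k/\zeta-1$ is square integrable. For the stationary process, put

$$G(t)=\mathbb E[\phi(\zeta_0)\phi(\zeta_t)],\qquad G_g(t)=\frac{g^2}\varepsilon G\Big(\frac{g^2t}\varepsilon\Big)\qquad(t\ge0),$$

and let these kernels vanish for $t<0$. By the spectral theorem, $G$ is a positive mixture, of finite mass, of exponentials with rates bounded below. The generator maps $\zeta$ to $\phi$, so $\int G=-\mathbb E[\zeta\phi]=1$. The symbol $*$ always denotes convolution in time.

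For a unit vector $n$ and a density $\rho$, let

$$\mathbb NA=\rho\,(n\cdot An)\,n\otimes n .$$

Let $\mathcal J$ be spatial convolution with $\delta^{-2}J(x/\delta)$, where $J\in C_c^\infty$ is a radial probability density with $\hat J\ge0$.

**Lemma 3.3.** *Let $n$, $\rho\in[0,\kappa]$, $g>0$ and $\vartheta\in[0,1]$ be constant, and put*

$$\mathbb M=\mathbb N+\vartheta\mathcal J\mathbb N(G_g*-1).\tag{3.2}$$

*Then $1-\mathcal R\mathbb M$ has an inverse $\sum_im_i(D)\,k_i*$, where the $k_i$ are measures on $[0,\infty)$. The series converges absolutely for every Mikhlin norm of $m_i$ and the norm $\int(1+g^2t/\varepsilon)\,d|k_i|$. The bounds are uniform in all parameters, including $\delta\in[0,\infty]$.*

*Proof.* The symbol of $\mathcal R\mathbb M$ has rank one. After rescaling time, it suffices to invert $1+c_1+c_2G*$, where

$$(c_1,c_2)=\rho(n\cdot Ln)^2\big(1-\vartheta\hat J(\delta\xi),\ \vartheta\hat J(\delta\xi)\big).$$

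The Laplace transform of $G$ has nonnegative real part in the closed right half-plane. By the Wiener–Gelfand theorem, the inverse exists in the algebra obtained by adjoining a unit to $L^1(\mathbb R_+,(1+t)dt)$. It is smooth in $(c_1,c_2)$ near $[0,\kappa]^2$. Cut it off and expand it in a Fourier series in these two variables. The coefficients decay rapidly, while the Mikhlin norms of the resulting symbols grow polynomially. ∎

## 4 Linear problem and the blow-up profile

Let $F^{-1}$ be the gradient of a transported area preserving map, so that $D_tF=AF$. Put $n=Fe_1/|Fe_1|=(\cos\theta,\sin\theta)$, and let $O$ be the rotation by $\theta$. In the frame $O$, which rotates along a particle path, the velocity gradient is

$$\mathsf A=O^TAO-O^TD_tO=\begin{pmatrix}g&2w\\0&-g\end{pmatrix},\qquad g=n\cdot An,\quad 2w=n\cdot An^\perp+n^\perp\cdot An .$$

We encode it in the complex number

$$z=\Omega g+2iw,\qquad\Omega=\sqrt{4+\kappa}.$$

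Linearize the equation $A=\mathcal R\mathbb NA$ about a spatially homogeneous state. Denote perturbations by a tilde, and let $H=\tilde FF^{-1}$. In the rotating frame, modulo constants,

$$
\begin{gathered}
\tilde A=\mathcal R\big[(\rho\tilde g+g\tilde\rho)\,e_1\otimes e_1+\rho g\tilde\theta\,(e_1\otimes e_2+e_2\otimes e_1)\big],\\
\tilde g=\tilde A_{11}+2w\tilde\theta,\qquad\tilde w=\tfrac12(\tilde A_{12}+\tilde A_{21})-2g\tilde\theta,
\end{gathered}\tag{4.1}
$$

$$(\partial_t+\mathsf Ax\cdot\nabla)H=[\mathsf A,H]+\tilde A,\qquad(\partial_t+\mathsf Ax\cdot\nabla)\tilde\rho=0,\qquad\tilde\theta=H_{21}.\tag{4.2}$$

The matrix $H$ is a trace free gradient, so $H=L(D)\mathfrak h$ for a scalar $\mathfrak h$.

Consider a plane wave with slope $q=\xi_2/\xi_1$, and put $Q=(1+q^2)^2+\rho q^2$. Then

$$L=\frac1{1+q^2}\begin{pmatrix}-q&-q^2\\1&q\end{pmatrix},\qquad\tilde\theta=\frac{\mathfrak h}{1+q^2}.$$

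If $\tilde\rho=0$ and $\rho=\kappa$, solving (4.1) gives

$$\tilde A=\Gamma H,\quad\Gamma=\frac{\kappa\,(2wq+g(q^2-1))}Q,\qquad\tilde g=(2w-q\Gamma)\tilde\theta,\qquad\tilde w=\big(\tfrac12(1-q^2)\Gamma-2g\big)\tilde\theta .$$

The last two identities combine into

$$\tilde z=z\,Z(q)\,\mathfrak h,\qquad Z(q)=\frac{\kappa q(1-q^2)-i\Omega(1+q^2)^2}{(1+q^2)\,Q}.\tag{4.3}$$

It will be important that $Z$ does not depend on $z$. By (4.2), the wave evolves according to

$$\dot q=2(gq-w),\qquad\frac d{dt}\tilde\theta=(\Gamma-2g)\tilde\theta .\tag{4.4}$$

If instead $\tilde\theta=0$, then for any $\rho$,

$$\tilde g=-\frac{q^2}Q\,g\tilde\rho,\qquad\tilde w=\frac{q(1-q^2)}{2Q}\,g\tilde\rho .\tag{4.5}$$

Our basic flow is $(g,w)=(1,\sqrt3)$, that is, $z_0=\Omega+2\sqrt3\,i$. The slope $q=\sqrt3$ is stationary, and its growth rate is

$$\lambda=\Gamma(\sqrt3)-2=\frac{2(\kappa-16)}{3\kappa+16}>0 .$$

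Put $\mu=\lambda/4$. In the rest of this section, $\rho=\kappa$ and $\tilde\rho=0$.

**Lemma 4.1.** *There is $\eta\in(0,1)$ with the following property. If $|\log(z/z_0)|\le\eta$ on $[-s,0]$, then every wave satisfies $|\mathfrak h(-s)|\le Ce^{-3\mu s}|\mathfrak h(0)|$. If $\gamma$ is small, then also*

$$\|H(-s)\|\le Ce^{-2\mu s}\|H(0)\|$$

*in both $\dot C^\gamma$ and $\mathcal H$.*

*Proof.* We have $\dot{\mathfrak h}/\mathfrak h=\Gamma-2g+4q(gq-w)/(1+q^2)$. For $z=z_0$, the flow of $q$ on the projective line has two hyperbolic fixed points, $\sqrt3$ and $\infty$. The rate equals $\lambda$ at the first and $2$ at the second. For small $\eta$, each trajectory spends a bounded time outside fixed neighbourhoods of these points, in which the rate exceeds $3\mu$. This proves the first claim.

The backward solution operator for $\mathfrak h$ is the multiplier $m=\mathfrak h(-s)/\mathfrak h(0)$, followed by a linear change of variables of norm at most $e^{Cs}$. Since the flow preserves cyclic order, $\log m$ has total variation at most $Cs$. Thus $m$ is a superposition of indicator functions of sectors, with total weight at most $C(1+s)e^{-3\mu s}$. The norm of $m(D)$ on each $L^p$, $1<p<\infty$, has the same bound. Moreover, $\|m\|_{C^j(\mathbb S^1)}\le C_je^{C_js}$.

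Let $\varphi$ be a Littlewood–Paley kernel. For $\Lambda\ge1$,

$$\|m(D)\varphi\|_{L^1}\le C\Lambda^{2-2/p}\|m(D)\varphi\|_{L^p}+Ce^{Cs}/\Lambda .$$

Take $\Lambda=e^{C's}$ and then $p$ close to $1$. The right side is at most $Ce^{-5\mu s/2}$, and this bounds $m(D)$ on $\dot C^\gamma$.

Now let $\|f\|_{\mathcal H}\le1$. Take smooth cutoffs $\varphi_j$ supported in $D_{2^{j+1}}$ and equal to one on $D_{2^j}$. Modulo constants, $f=\sum f_j$, where

$$f_j=\varphi_j\,(f-f(2^je_1))-\varphi_{j-1}\,(f-f(2^{j-1}e_1)),\qquad\|f_j\|_{\dot C^\gamma}\le C2^{-j\gamma}.$$

On $|x|\approx r$, the scale invariant Hölder seminorm of $m(D)f_j$ is at most $Ce^{-5\mu s/2}(r2^{-j})^\gamma$. For $r>2^{j+3}$ it is also at most $Ce^{Cs}(2^j/r)^2$. Summing the smaller of the two bounds gives $Ce^{-5\mu s/2+C\gamma s}$. The change of variables costs another factor $Ce^{C\gamma s}$ in either space. The constants in the exponents do not depend on $\gamma$, so the lemma follows. ∎

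For a finite real measure $\mathfrak m$ on the projective line, define

$$\mathcal E[\mathfrak m,z](s)=\int Z(q(-s))\,\frac{\mathfrak h(-s)}{\mathfrak h(0)}\,d\mathfrak m(q(0)).$$

Under the hypothesis of Lemma 4.1, $|\mathcal E|\le C\|\mathfrak m\|e^{-3\mu s}$.

To an even function $\Psi\in C_c^\infty(D_1)$ we associate

$$H^\Psi(x)=\int_0^\infty(\nabla\nabla^\perp\Psi)(x/r)\,\frac{dr}r\in\mathcal H ,$$

where the integral converges modulo constants. Let $\mathfrak m_\Psi$ be the image of $(2\pi)^{-2}\widehat{\Delta\Psi}(\xi)\,d\xi$ under $\xi\mapsto q$. This measure is unchanged by the rescaling $\Psi\mapsto c^{-2}\Psi(c\,\cdot)$. Hence such measures are dense, in total variation, among the absolutely continuous ones.

If $H(0)=H^\Psi$, then by (4.3) we have $\tilde z/z=\int\varphi(x/r)\,dr/r$ at time $-s$. Here $\varphi$ is smooth and decaying, and $\varphi(0)=\mathcal E[\mathfrak m_\Psi,z](s)$. Frullani's formula gives

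$$\frac{\tilde z(-s,x/2)-\tilde z(-s,x)}{z(-s)}=\log2\cdot\mathcal E[\mathfrak m_\Psi,z](s).\tag{4.6}$$

Thus $\operatorname{Re}\mathcal E$ measures the amplification of the flow towards the origin, and $\operatorname{Im}\mathcal E$ measures its change of shape.

**Lemma 4.2.** *There is an absolutely continuous finite measure $\mathfrak m_*$ such that $E=\mathcal E[\mathfrak m_*,z_0]$ is real and smooth, and*

$$E(0)=1,\qquad v(s):=\int_0^sE>0\quad(s>0),\qquad v(\infty)=\frac1\beta,\quad0<\beta\le\min(\mu,10^{-6}).$$

*Proof.* Consider the two waves $q_\pm(t)=\sqrt3\pm e^{2t}$, $t\in\mathbb R$, with $\tilde\theta_\pm>0$. Write $Z(q_\pm)\mathfrak h_\pm=E_\pm-iI_\pm$, so that $I_\pm>0$. As $t\to-\infty$, each of $\mathfrak h_\pm,E_\pm,I_\pm$ is $e^{\lambda t}$ times a smooth function of $e^{2t}$. As $t\to+\infty$, we have $\tilde\theta_\pm\sim c_\pm e^{-2t}$ with $c_\pm>0$. Hence $E_\pm,I_\pm=O(e^{-2t})$ and $\mathfrak h_\pm=O(e^{2t})$.

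By (4.4), $\frac d{dt}(q\tilde\theta)=-\tilde g$. Therefore $\int\tilde g_\pm\,dt=\mp c_\pm$. Since $\tilde g_\pm=E_\pm+2\sqrt3\,I_\pm/\Omega$, the function

$$\Theta=E_+*I_--E_-*I_+=\tilde g_+*I_--\tilde g_-*I_+$$

has negative integral. Consequently $E_0=\Theta'-\lambda\Theta$ has positive integral.

For $t_1\in\mathbb R$, put

$$\mathfrak m=\sum_\pm\pm\int_{\mathbb R}(I_\mp'-\lambda I_\mp)(t_1-t)\,\mathfrak h_\pm(t)\,\delta_{q_\pm(t)}\,dt .$$

This measure is finite, because $I_\pm'-\lambda I_\pm=O(e^{(\lambda+2)t})$ at $-\infty$. The imaginary parts cancel by commutativity of convolution, and $\mathcal E[\mathfrak m,z_0](s)=E_0(t_1-s)$.

Let $V(t)=\int_{-\infty}^tE_0$, so that $\sup V>0$. Choose a regular value $c$ just below $\sup V$, and let $t_1$ be the first time at which $V=c$. Then $E_0(t_1)>0$, and $V(t_1)-V(t_1-s)$ is positive and tends to $c$. Moreover,

$$E_0(t_1)^2\le2\|E_0'\|_\infty(\sup V-c).$$

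So $\beta=E_0(t_1)/c$ can be made as small as we wish. Take $\mathfrak m_*=\mathfrak m/E_0(t_1)$. ∎

Let $S$ solve $yS'(y)=v(S(y))$ with $S(y)=y+O(y^2)$ at $0$. Then

$$S(y)=\beta^{-1}\log(1+y)+O(1),\qquad S'(y)\approx(1+y)^{-1}.\tag{4.7}$$

The real and imaginary parts of $Z$ are linearly independent. We may therefore fix $\Psi_1,\Psi_2$ with $\int Z\,d\mathfrak m_{\Psi_1}=1$ and $\int Z\,d\mathfrak m_{\Psi_2}=i$. For any $\eta_1>0$, there is then a function $\Psi_0$ with

$$\|\mathfrak m_{\Psi_0}-\mathfrak m_*\|\le\eta_1,\qquad\int Z\,d\mathfrak m_{\Psi_0}=1.\tag{4.8}$$

## 5 The Fokker–Planck equation in a strong flow

Fix a smooth even probability density $\psi^{\rm in}$ supported within distance $\varepsilon$ of the points $\pm(1-2\varepsilon)e_1$. In the rotating frame, a dumbbell satisfies

$$dR=(\mathsf A-\mathsf T)R\,dt+\sqrt{2\varepsilon}\,d\mathsf B,\qquad\mathsf T=\frac{2k\varepsilon}{1-|R|^2}.$$

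We start it at time $t_0$ with the law $\psi^{\rm in}$. The stress per unit density is $\hat\tau[z]=\mathbb E[\mathsf T\,R\otimes R]$.

Let $a\ge1/C_1$ be a function on $[t_0,t]$ with $a(t_0)\le C_1$, and put $W=a(t)/\varepsilon$. For $t_0\le t''\le t'\le t$, assume that

$$\frac{a(t'')}{C_1}\le a(t')\le C_1a(t'')\,e^{2\beta\int_{t''}^{t'}a},\qquad\frac1{C_1}\le\int_{t_0}^ta\le C_1\log W.\tag{5.1}$$

We consider histories, extended as constants before $t_0$, that satisfy

$$\frac a2\le g\le C_1a,\qquad|w|\le C_1a,\qquad|g(t)-g(t-h)|\le C_2\,a(t)\,(a(t)h)^{0.9\gamma'}.$$

**Proposition 5.1.** *There is $c>0$ such that, for large $W$, the following estimates hold at time $t$:*

$$\hat\tau[z]=(G_{g(t)}*g)\,e_1\otimes e_1+O(aW^{-1.7\gamma'}),\tag{5.2}$$

$$\hat\tau[z']-\hat\tau[z]=(G_{g(t)}*(g'-g))\,e_1\otimes e_1+O\big(a\mathfrak d(W^{-c}+\mathfrak d)\big),\qquad\mathfrak d=\sup_{[t_0,t]}\frac{|z'-z|}a,\tag{5.3}$$

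$$|\Delta_h\hat\tau|\le Ca\,(Wah)^{1/6}.\tag{5.4}$$

*The constant in (5.4) does not depend on $C_2$.*

*Proof.* Rescale time so that $a(t)=1$. The noise parameter becomes $1/W$. In the first three steps, the only assumptions we use on the history are $a/4\le g\le2C_1a$ and $|w|\le2C_1a$.

**Step one. Moments.** For a scalar Brownian motion $\mathsf b$,

$$d|R|=\Big(\frac{R\cdot\mathsf AR}{|R|}-\mathsf T|R|+\frac1{W|R|}\Big)dt-\sqrt{2/W}\,d\mathsf b .\tag{5.5}$$

Compare this with the same equation for $\mathsf A=CI$, whose invariant density is proportional to $re^{CWr^2/2}(1-r^2)^k$. The initial radius is dominated by this invariant law conditioned on an event of probability at least $c$. Since $k>1$, we obtain $\mathbb E\mathsf T^2\le C$ at all times.

It follows that $\mathbb E|\Delta_hR|\le C\sqrt{h/W}$ when $Wh\le1$. Truncating $\mathsf T$ at height $K$ changes $\hat\tau$ by $O(1/K)$. The truncated observable has Lipschitz constant at most $CWK^2$. The choice $K=(Wh)^{-1/6}$ proves (5.4).

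Next, $dR_2=-(g+\mathsf T)R_2\,dt+\sqrt{2/W}\,d\mathsf B_2$. Itô's formula and (5.1) give $\mathbb E|R_2|^{2m}\le C_m(Wa)^{-m}$ for every $m$.

**Step two. Extension and alignment.** Call an event *likely* if its complement has probability $O(W^{-20})$. Define $t_1$ by $\int_{t_1}^ta=1000\log W$, and put $t_1=t_0$ if there is no such time. On $[t_1,t]$ we have $a\ge cW^{-0.002}$. By the moment bounds and the maximal inequality, it is likely that $|R_2|\le W^{-0.49}$ throughout this interval.

Suppose that $t_1>t_0$. Solve $\dot q=2(gq-w)$ backward from $q(t)=0$. Then $q$ is bounded, and $P=R_1+qR_2$ satisfies

$$dP=(g-\mathsf T)P\,dt+\sqrt{2/W}\,(d\mathsf B_1+q\,d\mathsf B_2).$$

Consider a block of time on which $\int a=4\log W$. If $|P|\le1/2$ and $|R_2|\le W^{-0.49}$ on the block, then $\mathsf T\le C/W$ there. By variation of constants, a Gaussian variable of variance at least $c/W$ must then lie in an interval of length $CW^{-0.99}$, determined at the start of the block. This has conditional probability at most $CW^{-0.49}$. So it is likely that $|P|$ reaches $1/2$ during the first fifty blocks.

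As long as $|R_2|\le W^{-0.49}$, the drift in (5.5) is at least $a/20$ for $1/3\le|R|\le1-C/(Wa)$. Put $\zeta=1-|R|$. By the exponential martingale inequality, it is likely that $\zeta\le W^{-0.99}$ on the final interval with $\int a=500\log W$. If $t_1=t_0$, the initial distance from $\pm e_1$ is $O(W^{-0.998})$, and the same bound is likely on all of $[t_0,t]$.

Fix $\epsilon>0$, small compared with $\gamma'$, and put $t_2=t-W^{-1+3\epsilon}$. Since $a\approx1$ near $t$, the same argument makes $\zeta\le W^{-1+\epsilon}$ likely on $[t_2,t]$.

While $|R_1|\ge1/2$, the slope $Y=R_2/R_1$ satisfies

$$dY=\big(-2gY-2wY^2+O(1/W)\big)dt+d(\text{martingale}).$$

Stop this process when the bounds just obtained fail, and use variation of constants. We obtain a random variable $Y_*$, determined at time $t_2$, with

$$|Y_*|\le CW^{-0.49},\qquad|\mathbb EY_*|\le W^{-0.9},$$

such that $|Y-Y_*|\le W^{-0.9}$ on $[t_2,t]$ is likely.

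**Step three. Reduction to one dimension.** On a likely event, (5.5) reads on $[t_2,t]$

$$d\zeta=\Big(\frac k{W\zeta}-g-2wY_*+O(W^{-0.9})\Big)dt+\sqrt{2/W}\,d\mathsf b .$$

Fix a constant $g_0\approx1$. Let $\zeta^g$ solve $d\zeta^g=(k/(W\zeta^g)-g)\,dt+\sqrt{2/W}\,d\mathsf b$, started independently at $t_2$ from the stationary law for $g_0$. Put $\mathcal T[g]=\mathbb E[k/(W\zeta^g(t))]$.

The difference of two solutions with the same noise decays at the rate $k/(W\zeta\zeta')$, which likely exceeds $cW^{1-2\epsilon}$. So the initial value is forgotten by time $t$, up to an error $O(e^{-cW^\epsilon})$. By comparison, and up to this error, $\zeta(t)$ likely lies between the values of the two processes with coefficients $g+2wY_*\pm CW^{-0.9}$. All the tensions involved have bounded second moments. Hence unlikely events, and values of $\zeta$ below $W^{-5}$, make negligible contributions.

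Girsanov's formula gives the following general bound. Suppose a drift is varied linearly, and the associated Girsanov martingale has quadratic variation at most $V$. Then the $j$-th derivative of an expectation is at most $C_jV^{j/2}$ times the $L^2$ norm of the observable. In particular, the $j$-th derivative of $\mathcal T$ in a bounded direction is $O(W^{3j\epsilon/2})$.

Condition on $Y_*$ and expand $\mathcal T$ to first order. The terms linear in $Y_*$, including the one in $\hat\tau_{12}$, are controlled by $|\mathbb EY_*|$. We obtain

$$\hat\tau[z]=\mathcal T[g]\,e_1\otimes e_1+O(W^{-0.8}).\tag{5.6}$$

**Step four. Linear response.** Take $g_0=g(t)$, so that $\mathcal T[g_0]=g_0$. In the variables of Section 3, the derivative of the stationary density is $\phi$ times that density. Duhamel's formula therefore shows that the derivative of $\mathcal T$ at $g_0$ is convolution with $G_{g_0}$, up to an exponentially small tail. On $[t_2,t]$ we have $|g-g_0|\le CW^{-0.9\gamma'(1-3\epsilon)}$. Taylor's formula now gives (5.2). It also shows that the derivative of $\mathcal T$ at $g$ is $G_{g_0}*$ up to $O(W^{-c})$.

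It remains to differentiate the error in (5.6). Let $e(y)$ be this error for the history $z+yz_1$, where $|z_1|\le a$ and $|y|\le1/4$. We know that $|e|\le CW^{-0.8}$. For the process $R$, the Girsanov bound applies with $V\le CW\int a^2\le CW\log W$. Hence $|e''''|\le C(W\log W)^2$. The Landau–Kolmogorov inequality gives

$$|e'(0)|\le CW^{-0.6}(W\log W)^{1/2}\le CW^{-c}.$$

Integrating along the segment from $z$ to $z'$ proves (5.3). ∎

## 6 Approximate solutions and a priori estimates

Let $\alpha$ be small, and put $\varepsilon=e^{-1/\alpha}$ and $\ell=e^{-1/\varepsilon}$. We work on the time interval $[-3T,0]$. In $D_1$ we use the variable

$$\sigma=\alpha\log(1/|x|)-2,$$

and we write $r_\sigma$ for the corresponding radius. Fix a smooth nondecreasing function $\varrho(\sigma)$, equal to $0$ for $\sigma\le-1$ and to $\kappa$ for $\sigma\ge0$.

We truncate the construction at a level $N\in[0,N_0]$. For the homotopy in Section 7, we also allow $\varrho$ to be multiplied by a number in $[0,1]$ when $N=0$. The mollification length $\delta$ is small in terms of $\alpha$ and $N_0$.

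The reference flow $z_*$ and the weight $\omega$ are defined by

$$\bar\sigma=\min(\sigma_+,N),\qquad s=S(|t|e^{\bar\sigma}),\qquad a=-\partial_ts,\qquad\omega=\alpha\,e^{-\mu s-(\sigma-N)_+},$$

$$z_*=a\,\big(\Omega\,b(\sigma)+2\sqrt3\,i\big),\qquad b(\sigma)=\Big(\frac{2+\Omega}{2+\sqrt{4+\varrho(\sigma)}}\Big)^2 .$$

Thus $s$ is the strain that remains before time $0$. The functions $s$, $\log a$ and $\log\omega$ have bounded derivatives in $\sigma$, and $\partial_\sigma\log a=E(s)$ for $0<\sigma<N$. By (4.7),

$$a\approx\frac1{|t|+e^{-\bar\sigma}}\approx e^{\bar\sigma-\beta s},\qquad\omega\le C\alpha\,ae^{-\sigma},\qquad\sum_{r\le r'\le1}(a\omega)(r')\le Ca(r).\tag{6.1}$$

Here and below, sums over radii are dyadic. We put $W=a/\varepsilon$.

The unknowns are a continuous even stress $\Pi$ on $[-3T,0]\times\bar D_1$, extended by zero, and a continuous function $\chi:[0,N_0]\to\mathbb C$. They determine the following objects.

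*Final data.* Put $\Psi^\varsigma=\Psi_0+\operatorname{Re}\chi(\varsigma)\Psi_1+\operatorname{Im}\chi(\varsigma)\Psi_2$. Define area preserving maps by

$$\partial_\varsigma X_\varsigma=r_\varsigma\,O_\varsigma(\nabla^\perp\Psi^\varsigma)(O_\varsigma^TX_\varsigma/r_\varsigma),\qquad X_0={\rm id},\qquad0\le\varsigma\le N,\tag{6.2}$$

where $O_\varsigma$ rotates $e_1$ to the direction of $\nabla X_\varsigma(0)e_1$.

*The Navier–Stokes flow.* Fix a smooth function $\vartheta(t)\in[0,1]$, equal to $0$ for $t\le-2T$ and to $1$ for $t\ge-T$. Let $A_\infty$ be the matrix $\mathsf A$ with $(g,w)=(b(-1),\sqrt3)$. Fix an odd divergence free field $U_0\in C_c^\infty$ with $\nabla U_0(0)=A_\infty$. Let $\mathfrak u$ solve the momentum equation in (3.1) with stress $\vartheta\Pi$ and datum $\mathfrak u(-3T,x)=\ell^{-1}U_0(\ell x)$.

*The backward problem.* With $F=(\nabla\Phi)^{-1}$, and with $n,\theta,O,z,\mathbb N$ defined as before, solve

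$$
\begin{gathered}
D_t\Phi=0,\quad D_t\rho=0,\qquad\Phi(0)=X_N^{-1},\quad\rho(0)=\varrho(\sigma),\\
u=\mathcal J\mathfrak u+\mathcal S(1-\vartheta\mathcal J)\mathbb N\nabla u\quad\text{in }D_2 .
\end{gathered}\tag{6.3}
$$

Outside $D_2$ we cut off the stream function of $u$. Put $f=\log(z/z_*)$.

*The polymers.* Let $\psi$ solve the Fokker–Planck equation in (3.1) with velocity $u$ and datum $\psi(-3T)=\rho\,\psi^{\rm in}(O^TR)$.

An *approximate solution* is a fixed point of the map

$$(\Pi,\chi)\longmapsto\Big(\varepsilon\int_BR\otimes\nabla\mathcal U\,\psi\,dR,\ \ \varsigma\mapsto-f(0,r_\varsigma e_1)\Big).\tag{6.4}$$

It is *admissible* if the following bounds hold for all $t$, all $x,x'\in D_1$ with $d=d(x,x')\le1$, all $r\le1$ and all $h>0$:

$$|f|\le\eta,\qquad|A(t,e_1)-A_\infty|\le1,\tag{A1}$$

$$|F(x')F(x)^{-1}-I|\le K_1\,\omega\,d^\gamma,\tag{A2}$$

$$|A(x')-A(x)|\le K_2\,a\omega\,d^\gamma,\tag{A3}$$

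$$|\Delta_hA|_r\le M\mathfrak n_r,\qquad\mathfrak n_r=a(t,r)\,(e^{\sigma(r)}h)^{\gamma'}.\tag{A4}$$

Fields are extended as constants for $t<-3T$. We decrease $\eta$, in terms of $\kappa$ only, so that (A1) implies $g\ge3a/4$.

**Proposition 6.1.** *One can choose, in this order, $\eta_1$ and $T$ small, $K_1$, $K_2$ and $M$ large, and $\alpha$ small, so that every admissible approximate solution satisfies (A1)–(A4) with the right sides halved. The choices do not depend on $N_0$ or $\delta$.*

*Proof.* Unless stated otherwise, $C$ may depend on $\eta_1,T,K_1,K_2$, but not on $M$ or $\alpha$. The notation $o(1)$ refers to $\alpha\to0$ with all the other constants fixed. It is uniform over admissible solutions.

**Step one. Consequences of admissibility.** Summing (A3) over scales and using (6.1), we get $|A|\le Ca$. Since $u$ is odd, $|u|\le Ca|x|$. Therefore

$$|D_t\sigma|\le C\alpha a,\qquad D_ts=-a(1+O(\alpha)).$$

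It follows that $\rho$ vanishes for $\sigma\le-5/4$, is constant for $\sigma\ge C\alpha$, and satisfies $|\nabla\rho|\le C\alpha/|x|$. It also follows that (5.1) holds along particle paths in the support of $\rho$, for $t\ge-5T/2$.

Chaining (A2) and (A3), we obtain for all $x,x'\in D_1$

$$|\theta(x')-\theta(x)|+|\rho(x')-\rho(x)|+\frac{|A(x')-A(x)|}{a(x)}\le C\omega(x)\min\big(d^\gamma,d^{1/(4p_0)}\big).\tag{6.5}$$

We next claim that

$$|\Delta_hA|\le C_M\,a\,(ah)^{0.9\gamma'}.\tag{6.6}$$

We may assume that $ah$ is small. If $e^\sigma\le a(ah)^{-1/20}$, interpolate between (A4) and (A3) on an annulus. The resulting exponent is $0.95\gamma'\cdot\gamma/(\gamma+2/p_0)>0.9\gamma'$. Otherwise, move outward to the radius at which $e^\sigma=a(ah)^{-1/20}$. By (A3) and (6.1), this changes $A$ by at most $Ca(ah)^{1/20}$, and the first case applies. This proves (6.6). The same bound holds for $z$ along particle paths.

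Follow two particles with $d\le1$ backward from time $t$. Their radii and their distance change only through the symmetric part of $A$. As long as $\omega(1+d)^\gamma$ is small, (A1) and (6.5) show that $d$ grows at a rate at most $C_\kappa a$, where $C_\kappa$ depends only on $\kappa$. Meanwhile $\omega$ decays at the rate $(\mu+O(\alpha))a$. We require $C_\kappa\gamma<\mu/2$, so that the smallness persists. The two histories then satisfy $\mathfrak d\le C\omega d^\gamma$, with the right side evaluated at time $t$.

Since $\Pi=\rho\,O\hat\tau O^T$, Proposition 5.1 now gives, at times after $-5T/2$,

$$|\Pi-\mathbb NA|\le aW^{-c},\qquad|\Pi(x')-\Pi(x)|\le Ca\omega d^\gamma,\qquad|\Delta_h\Pi|\le Ca\big((Wah)^{1/6}+(ah)^\gamma\big).\tag{6.7}$$

**Step two. Inertia and the exterior region.** In $D_2$, the equation for $u$ can be written as

$$A=\nabla U+\mathcal R\tau,\qquad U=\mathcal J(\mathfrak u-\mathcal S\vartheta\Pi),\qquad\tau=\mathbb NA+\vartheta\mathcal J(\Pi-\mathbb NA).\tag{6.8}$$

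We claim that

$$\nabla U(t,0)=A_\infty+O(T)+o(1),\qquad|\nabla U(t,x)-\nabla U(t',x')|\le C\big(|t-t'|^{\gamma/2}+|\ell(x-x')|^\gamma\big),\tag{6.9}$$

where the constant in $O(T)$ depends only on $U_0$.

Pass to the variable $\ell x$, in which the Reynolds number is one. By (6.7) and the bound $a\le C|x|^{-\alpha}$, the rescaled stress $\Pi'=\vartheta\Pi(\cdot/\ell)$ is $O(\ell^{2/m}/\varepsilon)=o(1)$ in $C^\gamma_tL^m$, for $2\le m\le4/\gamma$. Let $v$ solve the time dependent Stokes system with force $\operatorname{div}\Pi'$ and zero datum. Then

$$\nabla v-\mathcal R\Pi'=\int_0^\infty\Delta e^{h\Delta}\,\mathcal R\,\Delta_h\Pi'\,dh .$$

The heat kernel bounds with $m=4/\gamma$ show that this is $o(1)$ in $L^\infty_tC^\gamma\cap C^{\gamma/2}_tL^\infty$. They also show that $v=o(1)$ in $L_t^\infty(H^1\cap W^{1,m})$.

Subtract from the velocity both $v$ and the smooth unforced Navier–Stokes solution. The remainder solves a perturbed Navier–Stokes system with zero datum. Its force is the divergence of a tensor that is $o(1)$ in $L^\infty_t(L^2\cap C^{1/2})$. By parabolic Schauder estimates, the gradient of the remainder is $o(1)$ in $L^\infty_tC^{1/2}\cap C_t^{1/4}L^\infty$. This proves (6.9).

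In the region $\sigma\le-3/2$, the radius of the support of $\tau$ is at most $e^{-c/\alpha}|x|$. Hence $\mathcal R\tau$ and $|x|\nabla\mathcal R\tau$ are $O(e^{-c/\alpha})$ there. The improved bounds (A1)–(A3) follow in this region, with $f=O(T)+o(1)$. Likewise, (6.7), (A4) and the boundedness of $\mathcal R$ on $L^{p_0}$ give

$$|\Delta_hA-\Delta_h\nabla U|_r\le Ce^{-c/\alpha}M\mathfrak n_r\qquad(\sigma\le-3/2).\tag{6.10}$$

Here we bound $\Delta_h\Pi$ by the last estimate in (6.7) when $ah\le W^{-3/2}$, and by (5.2) otherwise; the details are given at (6.11) below, which uses only Step one. From now on we assume $\sigma\ge-3/2$.

**Step three. Linearization.** Take a sequence of admissible solutions with $\alpha\to0$, together with points $(t,x)$ and numbers $d$. We assume that either $d\equiv1$ or $d\to0$. Let $X$ be the particle path through $(t,x)$, and let $O$ be the frame along it. Write physical points as $|x|Ox'$ in the first case, and as $X+d|x|Ox'$ in the second.

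From each field, subtract its value on $X$, express the result in the frame $O$, and divide by $\omega(t,x)d^\gamma$. Divide rates and stresses by $a$ as well. We call this a *zoom*, and denote the normalized differences by a tilde.

By (6.5) and (6.7), at time $t$ a subsequence converges in $\mathcal X$ and locally uniformly, away from the origin in the first case. The limits belong to $\mathcal H$ in the first case and to $\dot C^\gamma$ in the second.

*We claim that the limits satisfy (4.1).* The term $\nabla U$ disappears by (6.9), because $\omega\ge c\alpha|x|^{C\alpha}$. The claim is therefore clear if $\vartheta(t)=0$.

Otherwise, measure the time before $t$ in the unit $\varepsilon/g^2$, and take weak-$*$ limits on $(-\infty,0]$. The strain over a bounded interval of this time is $O(1/W)$. In the limit the particles do not move, and $\tilde\theta$ and $\tilde\rho$ do not depend on time. By (6.6), neither do the coefficients. Thus (5.2), (5.3) and (6.8) give

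$$\tilde A=\mathcal R(\mathbb M\tilde A+\mathfrak f).$$

Here $\mathbb M$ is as in Lemma 3.3, and $\mathfrak f$ collects the terms of (4.1) containing $\tilde\theta$ and $\tilde\rho$. By that lemma, the weak limit is the time independent solution $\tilde A^0$ of (4.1).

Since $G$ is integrable, $G_g*\tilde A$ converges to $\tilde A^0$ at the time $t$ itself. The limit at that time therefore solves

$$\tilde A=\mathcal R\big[(1-\vartheta\mathcal J)\mathbb N\tilde A+\vartheta\mathcal J\mathbb N\tilde A^0+\mathfrak f\big].$$

The only solution of this equation is $\tilde A^0$. This proves the claim.

Now use the strain $\int a\,dt$ along $X$ as the time variable. Let $H$ be the normalized version of $F\,F(X)^{-1}-I$. By (A2), (A3) and the equation $D_tF=AF$, a subsequence converges locally uniformly in space and time. The limit is a trace free gradient, because $F^{-1}$ is a gradient with determinant one. The velocity in the zoom converges to $\mathsf Ax'$. Applying the claim at each time, we see that the limit solves (4.1)–(4.2).

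We also need the final data. Put $r_x=\max(|x|,r_N)$. Differentiating (6.2) twice gives, at $t=0$,

$$(\partial_jF)F^{-1}=\alpha\int_{r_x<r<r_0}P_r\,\big(\nabla^2V_r(y_r/r)\,\partial_jy_r\big)\,P_r^{-1}\,\frac{dr}{r^2}.$$

Here $V_r$ is the rotated vector field used at the stage $r_\varsigma=r$. The point $y_r$ is the position at that stage of the point ending at $x$, and $P_r$ is the Jacobian from that stage to the end. We have $|P_r^{\pm1}|+|\nabla y_r|\le C(r/r_x)^{C\alpha}$. Hence

$$|(\nabla F)F^{-1}|\le C\alpha/r_x\le C\omega/|x|,$$

with $C$ independent of $K_1$ and $K_2$.

The frame $O_\varsigma$ and the function $\chi$ change by $O(\alpha)$ over each dyadic scale. Consider a zoom of the first kind at $t=0$. By dominated convergence, $H\to H^{\Psi^\sigma}$ if $\sqrt\alpha\le\sigma\le N-\sqrt\alpha$. If $\sigma\le-\sqrt\alpha$ or $\sigma\ge N+\sqrt\alpha$, then $H\to0$.

**Step four. Improvement of (A2) and (A3).** In this step, constants do not depend on $K_1$ or $K_2$. Suppose that (A2) fails with the constant $K_1/2$ along a sequence $\alpha\to0$. A zoom at the offending pairs gives a solution of (4.1)–(4.2) with $\|H\|\ge K_1/2$ at the base time. There are three cases.

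- If $\bar\sigma\to0$, the remaining strain is $O(T)$. The final data and $\tilde\rho$ are bounded, so Gronwall's inequality gives $\|H\|\le C$.
- If $\bar\sigma$ stays away from zero and $s$ is bounded, then $\rho=\kappa$ and $\tilde\rho=0$. The final data have norm at most $Ce^{\mu s}$. Lemma 4.1 gives $\|H\|\le Ce^{-\mu s}$.
- If $s\to\infty$, the limit exists for all later times, and after a strain $s'$ its norm is at most $K_1e^{\mu s'}$. Lemma 4.1 with $s'\to\infty$ gives $H=0$.

Each case is impossible if $K_1$ is large.

If (A3) fails with the constant $K_2/2$, a zoom and (4.1) give

$$K_2/2\le\|\tilde A\|\le C(\|\tilde\theta\|+\|\tilde\rho\|)\le C(K_1+1).$$

This is impossible if $K_2$ is large.

**Step five. Improvement of (A4).** We have to show that rapid fluctuations in time are amplified no faster than the flow itself. Put $Y=\Delta_hA$. We first prove that

$$\Delta_h[\vartheta(\Pi-\mathbb NA)]=\vartheta\mathbb N(G_g*Y-Y)+O(\varepsilon^c)\big(|Y|+a(ah)^{\gamma'}\big),\tag{6.11}$$

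where the convolution is taken at fixed $x$. The term containing $\Delta_h\vartheta$ is covered by the first bound in (6.7).

If $ah\le W^{-3/2}$, then each of $\Delta_h\Pi$, $(\Delta_h\mathbb N)A$ and $G_g*Y$ is $O(a(ah)^\gamma)$. This follows from (6.7) and the bounded variation of $G$, and it proves (6.11) in this case.

For $ah>W^{-3/2}$, we use (5.2). Replacing the convolution along the path by the convolution at fixed $x$ costs $O(aW^{-\gamma})$. Therefore

$$\Pi-\mathbb NA=\mathbb N(G_g*A-A)+O(aW^{-1.7\gamma'}),$$

and $W^{-1.7\gamma'}\le W^{-0.2\gamma'}(ah)^{\gamma'}$. Now apply $\Delta_h$. By (6.6), the terms in which it falls on $\mathbb N$ or on the parameter $g$ carry a factor $W^{-c}$. This proves (6.11).

The equation $D_t\theta=n^\perp\cdot An$ and (6.5) show that $\Delta_h\theta$ is $O((ah)^\gamma)$ for $ah\le1$. They also show that its oscillation on a dyadic annulus is $O(\alpha(ah)^\gamma)$. The latter bound holds for $\Delta_h\rho$ as well. Hence $(\Delta_h\mathbb N)A$ oscillates by $O(\alpha a(ah)^\gamma)$ on such an annulus. For $ah>1$, this last bound follows directly from (6.5).

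Fix $t$. Let $\mathbb M$ be given by (3.2), with the coefficients evaluated at $(t,x)$. Let $\mathbb M_r$ be the same operator with the coefficients frozen at $(t,re_1)$. Put $\Lambda_r=a(t,r)^2/\varepsilon$ and

$$\|\varphi\|_r=\sup_{t'\le t}\frac{\|\varphi(t',r\,\cdot)\|_{\mathcal X}}{1+\Lambda_r(t-t')}.$$

By (6.6), freezing the coefficients in time costs $o(\alpha)\mathfrak n_r$ in this norm. The term $\nabla U$ and the region $|x|\ge1$ are equally negligible. Thus (6.8), (6.11) and Lemma 3.3 give, modulo constants,

$$Y=(1-\mathcal R\mathbb M_r)^{-1}\mathcal R\,(\mathbb M-\mathbb M_r)Y+\mathfrak b,\qquad\|\mathfrak b\|_r\le C\alpha\mathfrak n_r.\tag{6.12}$$

By (6.5) and (A4), it follows that $\|Y\|_r\le C\alpha M\mathfrak n_r$ for every $r$.

Let $Y_r(t')$ be the mean of $Y$ over $D_r$. Chain the last estimate over scales, using that $\mathfrak n_r$ and $\Lambda_r$ vary at most like $r^{\pm C\alpha}$. We see that $Y$ may be replaced by $Y_r$ on the right of (6.12), with an error $C\alpha^2M\mathfrak n_r$. Taking means gives

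$$Y_{r/2}=(1+\mathcal K_r)Y_r+O\big(\alpha(1+\alpha M)\mathfrak n_r\big),\tag{6.13}$$

in the same weighted supremum norm in time. Here $\mathcal K_r$ is convolution with a matrix valued measure on $[0,\infty)$. Its mass is $O(\omega)$ and its first moment is $O(\omega/\Lambda_r)$.

Let $\Sigma$ be a large constant. Let $\mathcal P$ be the product of the factors $1+\mathcal K_r$ between two levels $\sigma_1<\sigma_2\le\sigma_1+\Sigma$. We claim that

$$\|\mathcal P\|_{\dot C^{\gamma'}(\mathbb R)\to\dot C^{\gamma'}(\mathbb R)}\le C\,\frac{a(t,\sigma_2)}{a(t,\sigma_1)}\tag{6.14}$$

for small $\alpha$, with $C$ independent of $\Sigma$.

A range of radii on which $\sum\omega\le C$ contributes only a bounded factor. By (6.1), this covers the cases $|t|\ge T$ and $N=0$, and the ranges $\sigma\le1$ and $\sigma\ge N$. In the remaining range, $\vartheta=1$ and $\rho=\kappa$. Since $\delta\ll r_{N_0}$ and the coefficients are Hölder continuous, we may also replace $\mathcal J$ by the identity in $\mathcal K_r$, with a negligible error.

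Let $\mathcal K_r^0$ be the total integral of $\mathcal K_r$. Up to $O(\omega^2)$, it describes the response (4.1) to the perturbation $\theta-\theta(re_1)$. For a constant trace free matrix $\mathsf Y$, let $z_r(\mathsf Y)$ be its number $z$ in the frame given by the mean of $\theta$ over $D_r$. By (4.3), there is a complex number $c_r=1+O(\omega)$, independent of $\mathsf Y$, such that

$$z_{r/2}\big((1+\mathcal K_r^0)\mathsf Y\big)=(c_r+O(\omega^2))\,z_r(\mathsf Y).$$

By Step three, the means of $A$ itself satisfy this recursion with a relative error $o(\omega)$. Their numbers $z_r$ have modulus comparable to $a$. Hence $\prod|c_r|\le Ca(\sigma_2)/a(\sigma_1)$. The antisymmetric part of $\mathsf Y$ does not feed back, and it changes by $O(\omega|z_r(\mathsf Y)|)$ at each step. These changes are summed by (6.1). So all consecutive products of the matrices $1+\mathcal K_r^0$ obey the bound in (6.14).

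Now consider bounded functions of time whose frequencies are comparable to $\Lambda$. This class is invariant under convolution. On it,

$$\|\mathcal K_r-\mathcal K_r^0\|\le C\omega\,\Lambda/\Lambda_r,\qquad\|\mathcal K_r\|\le C\omega\,\Lambda_r/\Lambda .$$

The first bound follows from the first moment. The second holds because now $\mathbb M=\mathbb N\,G_g*$, and both $G$ and $tG'$ have bounded variation. By (6.1),

$$\sum_r\omega\min(\Lambda/\Lambda_r,\ \Lambda_r/\Lambda)\le C .$$

Compare the factors of $\mathcal P$ with $1$ until $\Lambda_r$ first exceeds $\Lambda$, and with $1+\mathcal K_r^0$ afterwards. Duhamel's formula gives the bound in (6.14) on each Littlewood–Paley block. This proves (6.14).

Finally, iterate (6.13) from $\sigma_1=\max(\sigma-\Sigma,-3/2)$ to $\sigma$. By (A4), the mean of $A$ at the level $\sigma_1$ has $\dot C^{\gamma'}(-\infty,t]$ norm at most $CMa(t,\sigma_1)e^{\gamma'\sigma_1}$. If $\sigma_1=-3/2$, this norm is bounded independently of $M$, by (6.9) and (6.10). We obtain

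$$|Y(t)|_r\le\big(CMe^{-\gamma'\Sigma}+C_\Sigma(1+\alpha M)\big)\,\mathfrak n_r .$$

Choose $\Sigma$, then $M$, and then $\alpha$. This improves (A4).

**Step six. Improvement of (A1).** In this step, $C$ does not depend on $\eta_1,T,K_1,K_2,M$. The scales within $\sqrt\alpha$ of $\sigma=0$ or of $\sigma=N$ change $f$ by $o(1)$ in total, and we ignore them. At the other scales, we compute $f(t,x/2)-f(t,x)$ up to $o(\omega)$ by a zoom of the first kind.

Let $\sigma<0$. The limiting final data are $H=0$ and $\tilde\rho=-\varrho'(\sigma)\log|x'|$. This is a superposition of waves with uniformly distributed directions. The remaining strain is $O(T)$. The angular mean of the second symbol in (4.5) is zero, and that of $q^2/Q$ is

$$\frac1\rho\Big(1-\frac2{\sqrt{4+\rho}}\Big)=2\,\frac d{d\rho}\log\big(2+\sqrt{4+\rho}\big).$$

Thus, per unit of $\sigma$, the pair $(g,w)$ changes by $(gb'/b,0)+O(T)+o(1)$. Together with Step two, this gives $|f|\le CT+o(1)$ for $\sigma\le0$.

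Let $0<\sigma<N$. Formula (4.6) gives

$$f(t,x/2)-f(t,x)=\alpha\log2\,\Big\{\mathcal E[\mathfrak m_{\Psi^\sigma},z_0e^f](s)-E(s)\Big\}+o(\omega).\tag{6.15}$$

The history here is $f(\cdot,x)$ on $[t,0]$, parametrized by strain. For bounded $s$, it differs by $o(1)$ from the history along the particle path. For $s\to\infty$, both sides of (6.15) are $o(\omega)$, by Step four and Lemma 4.1.

At $t=0$, the expression in braces equals $\chi(\sigma)=-f(0,r_\sigma e_1)$, by (4.8). Hence

$$|\chi(\sigma)|+|f(0,x)|\le CTe^{-\sigma}+o(1).$$

For $t<0$, put $y=|t|e^\sigma$. The expression in braces is always $O(e^{-3\mu s})$. By (4.7), we can fix $y_2$ so that the scales with $y>y_2$ change $f$ by at most $\eta/8+o(1)$. For $y\le y_2$, let $\phi(y)$ be the supremum of $|f|$ over the set where $0\le\sigma\le N$ and $|t|e^\sigma\le y$. By (4.8) and the Lipschitz dependence of (4.4) on its coefficients, the expression in braces is at most

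$$C\big(y\,\phi(y)+y\,\eta_1+|\chi(\sigma)|\big).$$

Now choose $y_1>0$, depending on $M$ and $T$, so small that $\phi(y_1)\le CT+o(1)$. This is possible by (6.6) and the bound at $t=0$. Sum (6.15), starting from $\sigma=\max(0,\log(y_1/|t|))$. Since $d\sigma=dy/y$, we obtain

$$\phi(y)\le C(T+\eta_1)+o(1)+C\int_0^y\phi(y')\,dy',\qquad y\le y_2 .$$

By Gronwall's inequality, $\phi(y_2)\le\eta/8+o(1)$ if $T$ and $\eta_1$ were chosen small.

For $\sigma>N$, the limiting final data vanish, so the increments of $f$ are $o(\omega)$. Their sum is $o(1)$. Hence $|f|\le\eta/2$ everywhere. ∎

## 7 Finite time blow-up

**The proof of Theorem 2.1.** Fix the constants given by Proposition 6.1, with $\alpha\le\gamma$.

**Step one. Existence of admissible approximate solutions.** Fix $N_0$. For admissible solutions we have $a\le C$ and $\omega\approx|x|^\alpha$, with constants that now depend on $\alpha$ and $N_0$. So $\Phi$ is bounded in $C^{1,\alpha}$, and $\mathbb N^{1/2}$ has a modulus of continuity that does not depend on $\delta$.

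The last equation in (6.3) is a linear Stokes problem for $v=u-\mathcal J\mathfrak u$, with quadratic form

$$\|\nabla v\|_{L^2}^2+\langle(1-\vartheta\mathcal J)\mathbb N\nabla v,\nabla v\rangle .$$

For small $\delta$, the commutator $[\mathcal J,\mathbb N^{1/2}]$ is small on $L^2$. Since $1-\vartheta\mathcal J\ge0$, the form is coercive. This remains true near any admissible solution.

Fix such a $\delta$. The velocity then depends smoothly on $(\Phi,\rho,\mathcal J\mathfrak u)$. The Schauder estimates give

$$\|u\|_{C^{m+1,\alpha}}\le C_m\big(1+\|\Phi-{\rm id}\|_{C^{m+1,\alpha}}+\|\rho\|_{C^{m,\alpha}}\big),$$

where $C_m$ depends on $(\Phi,\rho)$ only through the norms with $m=0$. Standard transport estimates show that (6.3) is locally well posed for smooth data. They also show that all higher norms remain bounded as long as those with $m=0$ do.

The field $\mathcal J\mathfrak u$ is smooth in $x$, Lipschitz in $t$, and continuous with respect to $\Pi$. Hence the map (6.4) is defined and continuous near each admissible fixed point, jointly with the parameters. It is locally compact, since its values are bounded in a Hölder norm, by Lemma 3.1 and the proof of (5.4).

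Let $\mathcal O$ be the set of unknowns and parameters for which (6.3) is solvable on $[-3T,0]$ and satisfies (A1)–(A4) with strictly smaller constants. This set is open, because $(F,A)$ depends continuously on the unknowns in Hölder norms in $(t,x)$. By Proposition 6.1, the fixed points in $\mathcal O$ satisfy the halved bounds. Together with the higher estimates, this shows that they form a compact subset of $\mathcal O$. Their total Leray–Schauder index is therefore invariant under continuous changes of the parameters [10].

Decrease $N$ from $N_0$ to $0$, and then decrease the amplitude of $\varrho$ to $0$. At the end, the first component of (6.4) is zero and the second does not depend on $\chi$. There is exactly one fixed point. It is admissible, and it has index one. Hence there is an admissible approximate solution with $N=N_0$.

**Step two. Passage to the limit.** Let $N_0\to\infty$ and $\delta\to0$, keeping $\alpha$ fixed. On each interval $[-3T,t_1]$ with $t_1<0$, (6.1) gives $a\le C$ and $\omega\le C|x|^\alpha$, uniformly in $N_0$. So $A$, $n$, $\rho$ and $\vartheta\Pi$ are bounded in $C^\alpha(D_1)$. By Step one of Proposition 6.1, they are equicontinuous in time. Along a subsequence they converge uniformly.

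By Lemma 3.1, the distributions $\psi$ converge to a nonnegative solution of the Fokker–Planck equation. It belongs to $L^\infty_tC^\alpha(\mathcal L^p)$ for every $2\le p<\infty$, and its stress is the limit of $\Pi$. The fields $\mathfrak u$ converge to the Navier–Stokes solution with stress $\vartheta\Pi$.

For $t\ge-T$ we have $\vartheta=1$, and $\mathcal S(1-\mathcal J)\mathbb NA\to0$. So in the limit $u=\mathfrak u$ in $D_2$, which contains the support of $\psi$. Therefore $(\mathfrak u,\psi)$ solves (3.1) on $[-T,0)\times\mathbb R^2$, with no external force.

The proof of (6.9) shows that $\nabla\mathfrak u-\mathcal R\Pi$ is bounded in $C^\gamma(\mathbb R^2)$. Hence $(\mathfrak u,\psi)$ is a strong solution on every interval $[-T,t_1]$ with $t_1<0$. It is unique by Lemma 3.2.

**Step three. The singularity.** In the limit, $a\approx(|t|+|x|^\alpha)^{-1}$ in $D_1$. By (A1) and the bound $|A|\le Ca$, we have $|\nabla\mathfrak u|\approx a$ there. Where $\sigma\ge1$ we have $\rho=\kappa$, and (6.7) gives $|\Pi|\approx a$. These bounds extend to $x=0$ by continuity. Outside $D_1$ the stress vanishes, and $\nabla\mathfrak u$ is bounded.

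Take $-T$ as the initial time and undo the rescaling that led to (3.1). This proves Theorem 2.1. ∎
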